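\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\wt}{\widetilde}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\sw}{sw}

\title[Conformally symplectic barbell diffeomorphisms]
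{Conformally symplectic barbell diffeomorphisms of $S^1\times\R^3$ and of the Hopf surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Gromov's contractibility theorem for symplectomorphisms of $\R^4$ has no locally conformally symplectic (lcs) analogue: the lcs mapping class groups of $S^1\times\R^3$ and of the Hopf surface are not finitely generated. For every $n\geq2$ and every lcs structure with nonzero Lee class on $S^1\times\R^{2n-1}$ or $T^{2n}$, the group of compactly supported automorphisms has $\pi_{2n-4}$ of infinite rank. The classes are barbell diffeomorphisms, which we make conformally symplectic by an explicit construction. On the other hand, every lcs mapping class of the standard $S^1\times\R^3$ becomes trivial in a finite cover.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}

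The subject of this paper is the group $\Aut_c(M)$ of compactly supported automorphisms of a locally conformally symplectic (lcs) manifold, and its image in $\Diff_c(M)$. An lcs form on a manifold of dimension $2n\geq4$ is a nondegenerate $2$-form $\Omega$ with $d\Omega=\eta\wedge\Omega$ for a closed $1$-form $\eta$, the \emph{Lee form}. An automorphism is a diffeomorphism that multiplies $\Omega$ by a positive function. The basic examples come from a contact manifold $(Y,\ker\alpha)$ and a number $\ell>0$:
\begin{equation}\label{eq:standard}
  M=(\R/\ell\Z)\times Y,\qquad \Omega=e^{-s}d(e^s\alpha),\qquad \eta=-ds.
\end{equation}
The standard $Y=S^3$ gives the Hopf surface, the quotient of $\R^4\sm0$ by a dilation. We write $X_\ell$ for the lcs manifold $S^1\times\R^3$ given by the standard $Y=\R^3$.

The symplectic and contact relatives of $X_\ell$ all have weakly contractible groups of compactly supported automorphisms. This was proved by Gromov~\cite{Gr} for $\R^4$ and for the universal cover of $X_\ell$, by Evans~\cite{Ev} for the symplectic manifold $S^1\times\R^3=T^*S^1\times\R^2$, and by Eliashberg and Mishachev~\cite{EMi} for the contact $\R^3$. We settle the corresponding problem for $X_\ell$, and for its analogues in all dimensions, in the negative.

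\begin{mainthm}\label{mainT:infinite}
Let $M^{2n}$ be one of the manifolds
\[
  S^1\times\R^{2n-1}\ \ (n\geq2),\qquad T^{2n}\ \ (n\geq2),\qquad S^1\times S^3,
\]
with any lcs form whose Lee form is not exact. Then $\pi_{2n-4}\Aut_c(M)$ contains a free abelian subgroup of infinite rank that injects into $\pi_{2n-4}\Diff_c(M)$. For $S^1\times\R^3$ and $S^1\times S^3$ the group $\pi_0\Aut_c(M)$ is not finitely generated.
\end{mainthm}

Earlier work on $\Aut_c(M)$ mostly concerns the identity component. Haller and Rybicki~\cite{HR} studied its algebraic structure. Chantraine and Murphy~\cite{CM} and Bertelson, Chakravarthy and Sandon~\cite{BCS} proved rigidity theorems for Hamiltonian isotopies, the latter on manifolds of the form~\eqref{eq:standard}. To our knowledge it was not known whether $\Aut_c(X_\ell)$ is connected. The torus, which carries lcs forms with nonzero Lee class by Eliashberg and Murphy~\cite{EMu}, gives a further contrast. The smooth classes that we use pull a linear symplectic form on $T^4$ back to nonisotopic forms~\cite{T4}, so they contain no symplectomorphisms of that form.

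These smooth classes are the barbell diffeomorphisms of Budney and Gabai~\cite{BG1,BG2}, who proved that they are independent; related classes were found by Watanabe~\cite{Wa}. Our contribution is to make them conformally symplectic. A \emph{split barbell} consists of two disjoint balls $\Delta_1,\Delta_2$ of codimension one, and an arc $b$ from $\partial\Delta_2$ to $\partial\Delta_1$ which may pass through the interiors of the balls. A crossing point $p\in b\cap\Int\Delta_1$ has a \emph{return loop} $\gamma_p$, which follows $b$ from $p$ to its end on $\partial\Delta_1$ and goes back to $p$ inside $\Delta_1$.

\begin{mainthm}\label{mainT:realise}
Let $(\Delta_1,\Delta_2,b)$ be a split barbell in a connected lcs manifold $M$ of dimension $2n\geq4$. Suppose that
\[
  \int_{\gamma_p}\eta>0\qquad\text{for all }p\in b\cap\Int\Delta_1.
\]
Then its class in $\pi_{2n-4}\Diff_c(M)$ lies in the image of $\pi_{2n-4}\Aut_c(M)$.
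\end{mainthm}

The role of the Lee form is as follows. A barbell diffeomorphism is obtained by taking a tube that pierces $\Delta_1$, pulling it along $b$, and moving it around $\partial\Delta_2$. A Hamiltonian isotopy that does this needs a corridor along $b$ at least as wide as the tube. At each crossing point the corridor must in turn fit strictly inside the tube. The two requirements become compatible when the symplectic scale changes along $\gamma_p$, and an arbitrarily small change suffices. The method therefore says nothing about symplectomorphisms of $\R^{2n}$.

Our last result shows that Gromov's theorem survives on $X_\ell$ in a virtual form. In other words, every nontrivial mapping class of $X_\ell$ depends on winding around the circle, as those of Theorem~\ref{mainT:infinite} do.

\begin{mainthm}\label{mainT:virtual}
Let $\varphi\in\Aut_c(X_\ell)$. For all sufficiently large $m$, the compactly supported lift of $\varphi$ to the $m$-fold cover $X_{m\ell}$ is isotopic to the identity in $\Aut_c(X_{m\ell})$.
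\end{mainthm}

\subsection*{Outline}
In Section~\ref{sec:classes} we define barbell classes, give a criterion for recognizing them, and state the results of Budney and Gabai that we use. Theorem~\ref{mainT:realise} is proved in Section~\ref{sec:construction}. We first write down a Hamiltonian model in one Darboux chart, then put a neighborhood of the bar in a normal form, and finally transport the model along the bar. In Section~\ref{subsec:consequences} we deduce Theorem~\ref{mainT:infinite} and a corollary on symplectic balls in $\R^4$. Section~\ref{sec:covers} contains the proof of Theorem~\ref{mainT:virtual}.

%%%%%%%%%%%%%%%%%%%%%%
\section{The classes}\label{sec:classes}

\subsection{The setup}\label{subsec:setup}
Throughout, $d=2n\geq4$ and $I=[0,1]$, and corners are rounded where needed. For elements of $\pi_0$ or $\pi_1$, ``up to sign'' means ``up to inversion''.

If $\eta=d\vartheta$ on an open subset of an lcs manifold, then $e^{-\vartheta}\Omega$ is symplectic there. We call it a \emph{local symplectic form}. It can be continued along any path by continuing $\vartheta$, and continuation around a loop $\gamma$ multiplies it by $\exp(-\int_\gamma\eta)$. A local diffeomorphism between lcs manifolds is \emph{conformal} if it pulls one form back to a positive multiple of the other. Between connected symplectic manifolds this multiple is constant, because $d\geq4$.

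\subsection{Models}\label{subsec:models}
We follow \cite[\S2]{BG2}, and the description in terms of one moving arc in \cite[\S3.1]{FGHK}. Let $\sD$ be a $d$-ball, and let $H_1,H_2\cong D^1\times D^{d-1}$ be disjoint tubes around two unknotted and unlinked neat arcs. Let $\sG$ and $\sB$ be the closures of $\sD\sm H_2$ and $\sD\sm(H_1\cup H_2)$. Embeddings of a tube are required to agree with the inclusion near its two ends. The restriction fibration $\Diff_\partial(\sG)\to\Emb(H_1,\sG)$ has a connecting map $\partial$, and the core of a family of tubes sweeps out a sphere. This gives homomorphisms
\[
  \pi_{d-4}\Diff_\partial(\sB)\xleftarrow{\ \partial\ }\pi_{d-3}\Emb(H_1,\sG)\xrightarrow{\ \sw\ }\pi_{d-2}\sG\cong\Z,
\]
where the last isomorphism is the linking number with the core of $H_2$.

\begin{defn}\label{D:twirl}
A class $\tau\in\pi_{d-3}\Emb(H_1,\sG)$ is a \emph{twirl} if $\sw(\tau)=\pm1$ and $\tau$ is trivial in $\pi_{d-3}\Emb(H_1,\sD)$. The \emph{model barbell class} is $\partial\tau$.
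\end{defn}

\begin{lem}\label{L:twirl}
There is exactly one twirl up to sign. Exchanging the roles of $H_1$ and $H_2$ changes the model barbell class at most by a sign.
\end{lem}
\begin{proof}
Since $\sG$ is simply connected, $\sw$ is injective on $\pi_{d-3}$ of the space of unthickened arcs in $\sG$. This is a case of Dax's theorem~\cite{Dax,KT}, by which the kernel is a quotient of $\Z[\pi_1\sG\sm1]$. So the difference of two twirls with the same sweep is represented by a family of thickenings of the fixed core of $H_1$. We may shrink this family into a slightly larger tube $\sD'\subset\sG$ around $H_1$. The inclusion $\Emb(H_1,\sD')\to\Emb(H_1,\sD)$ is a weak equivalence, as $\sD$ can be shrunk into $\sD'$ keeping $H_1$ fixed. The difference is trivial in $\sD$, hence in $\sD'$, and hence in $\sG$.

For the remaining claims we resolve a double point, as in \cite[Prop.~2.1]{BG2}. Use coordinates $(z,x,y)\in\R^{d-2}\times\R^2$, and take thin tubes around the $x$-axis and the $y$-axis. Fix a bump function
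\begin{equation}\label{eq:bump}
  f\colon\R\to[0,1],\qquad f(0)=1,\qquad \operatorname{supp}f\subset(-1,1).
\end{equation}
For $v\in S^{d-3}$ and $s\in I$, add $sf(x)v$ to the $z$-coordinate of the first tube and $-(1-s)f(y)v$ to that of the second. The tubes become disjoint, so for each $s$ we get a map $S^{d-3}\to\Emb(H_1\sqcup H_2,\sD)$. For $s=1$ only the first tube moves. This family is a twirl, because letting $v$ range over the unit ball contracts it in $\sD$, with one transverse crossing of the cores. For $s=0$ the same holds with the tubes exchanged. The image of the family under the connecting map of $\Diff_\partial(\sD)\to\Emb(H_1\sqcup H_2,\sD)$ does not depend on $s$, once the complements are identified by isotopy.
\end{proof}

\begin{defn}\label{D:barbell}
A \emph{split barbell} in a $d$-manifold $M$ consists of disjoint embedded $(d-1)$-balls $\Delta_1,\Delta_2$ and an embedded arc $b$ from $\partial\Delta_2$ to $\partial\Delta_1$, called the \emph{bar}. The interior of $b$ misses the spheres $\partial\Delta_i$ and is transverse to the balls $\Delta_i$.

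Thicken the two balls and the bar separately, and glue the three pieces only at the ends of the bar. The result is a ball $\sD$ with an immersion $\iota\colon\sD\to M$, and it contains tubes $H_i=[-1,1]\times\Delta_i$. If the bar is thickened little enough, it meets the other two pieces again only inside these tubes, so $\iota$ embeds $\sB$. We then call $\iota$ a \emph{thickening}. The \emph{class} of the barbell is the element of $\pi_{d-4}\Diff_c(M)$ obtained by pushing $\partial\tau$ forward along $\iota|_{\sB}$ and extending by the identity.
\end{defn}

By uniqueness of tubular neighborhoods, two thickenings differ by an isotopy and a diffeomorphism of the triple $(\sD,H_1,H_2)$, which accounts for the choices of framings. Such a diffeomorphism takes twirls to twirls. So by Lemma~\ref{L:twirl} the class is well defined up to sign, depends only on the isotopy class of the barbell, and is symmetric in $\Delta_1$ and $\Delta_2$; compare \cite[Remarks~5.12]{BG1}. Return loops of points of $b\cap\Int\Delta_2$ are defined by exchanging the balls and reversing $b$.

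\subsection{The work of Budney and Gabai}\label{subsec:BG}
Let $\Diff_0(S^1\times S^3)$ denote the group of diffeomorphisms homotopic to the identity, and let $\Gamma$ be the quotient of $\pi_0\Diff_0(S^1\times S^3)$ by the classes supported in a ball.

\begin{thm}[\cite{BG1,BG2}]\label{T:BG}
For each $d\geq4$ there are split barbells $\delta_k\subset S^1\times\Int D^{d-1}$, $k\geq4$, whose bars cross each of the two balls exactly once, such that the following hold.
\begin{enumerate}
\item Their classes generate a subgroup of infinite rank in the abelian group $\pi_{d-4}\Homeo_\partial(S^1\times D^{d-1})$.
\item For $d=4$ their classes are linearly independent in the abelian group $\Gamma$. Distinct elements of $\Gamma$ take $\mathrm{pt}\times S^3$ to nonisotopic spheres.
\end{enumerate}
\end{thm}

The first part is the main result of~\cite{BG2}, and the second that of~\cite{BG1}. A different convention for framing the moving arc would change $\tau$ by an element coming from $\pi_{d-2}SO(d-1)$. This group is finite for even $d$ and zero for $d=4$, so the convention does not affect our use of the theorem.

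%%%%%%%%%%%%%%%%%%%%%%
\section{The construction}\label{sec:construction}

We write points of $\R^{2n}$ as $(z,w)$, with $z\in\R^{2n-2}$ and $w=(x,y)$, and we write the standard form as $\omega=\omega'+dx\wedge dy$. Let $Z(\rho)\subset\R^{2n-2}$ be the closed ball of radius $\rho$, and put
\[
  R=[-1,1]^2,\qquad S=[-2,2]^2,\qquad Q=Z(4)\times S.
\]

\subsection{A Hamiltonian twirl}\label{subsec:hamiltonian}
For $c\in\R^{2n-2}$ and $f$ as in~\eqref{eq:bump} define
\[
  P_c(z,x,y)=\big(z+f(x)c,\ x,\ y-f'(x)\,\omega'(c,z)\big).
\]
Along a path $c_t$, the isotopy $P_{c_t}$ has the velocity field
\[
  V_t=\big(f\dot c_t,\ 0,\ -f'\,\omega'(\dot c_t,z-fc_t)\big).
\]
It satisfies $\omega(V_t,\cdot)=dK_t$ for
\begin{equation}\label{eq:K}
  K_t=f(x)\,\omega'(\dot c_t,z)-\tfrac12f(x)^2\,\omega'(\dot c_t,c_t).
\end{equation}
Thus the maps $P_c$ are symplectic, and their Hamiltonians vanish wherever $f$ does.

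Fix a unit vector $v_0\in\R^{2n-2}$ and a smooth map $v\colon I^{d-4}\times I\to S^{d-3}$ of degree one that equals $v_0$ near the boundary of the cube. Set $c(u,t)=v(u,t)-v_0$. The maps $P_{c(u,t)}$ move the segment $\{z=0,\,|x|\leq1,\,y=0\}$ within the compact set
\[
  C=\big\{(f(x)(v-v_0),x,0): |x|\leq1,\ |v|=1\big\}.
\]
This set misses the line $\{z=-v_0,\ x=0\}$, since $f(0)=1$ and $v\neq0$. So we can choose $0<r<1/2$ such that $C$ misses the tube
\[
  H_2=\{|z+v_0|^2+x^2\leq r^2\}\cap Q.
\]

\begin{lem}\label{L:model}
There are a number $0<a<1/2$ and a smooth family $g_{u,t}$ of symplectomorphisms of $Q$, for $(u,t)\in I^{d-4}\times I$, with the following properties. Put $A=Z(2a)\times[-1,1]\times[-2a,2a]$.
\begin{enumerate}
\item The family is supported in a compact subset of $\Int(Z(4)\times R)\sm H_2$, and $g_{u,t}=\id$ if $t=0$ or $u\in\partial I^{d-4}$.
\item On $A$ we have $g_{u,t}=P_{c(u,t)}$. In particular $g_{u,1}$ is the identity on $A$.
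\item For all $s\in I$ and all $(u,t)$, the set $P_{sc(u,t)}(A)$ lies in $\{|z|<4,\ |x|\leq1,\ |y|<1\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $K_{u,t}$ be the function~\eqref{eq:K} for the path $t\mapsto c(u,t)$. Choose a function $\mu$ with compact support in $\{|z|<4,\,|y|<1\}\sm H_2$ that equals $1$ near $C$. Let $g_{u,t}$ be the Hamiltonian isotopy generated by $\mu K_{u,t}$. Then (1) holds. For small $a$, compactness shows that all the sets $P_{c(u,t)}(A)$ lie in the interior of $\{\mu=1\}$, which gives (2). Property (3) holds for $a=0$, since $|c|\leq2$, and hence for small $a$.
\end{proof}

\subsection{From barbells to symplectic ribbons}\label{subsec:ribbons}
Let $(\Delta_1,\Delta_2,b)$ be a split barbell in a connected lcs manifold $M$. Choose disjoint charts $\psi_1,\psi_2$ around the two balls, defined on a neighborhood of $Q$, in which the barbell looks as follows.
\begin{itemize}
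\item In the chart $\psi_2$ we have $\Delta_2=H_2\cap\{y=0\}$. The bar runs from $\partial\Delta_2$ to the origin and leaves along the positive $y$-axis. Otherwise it meets the chart only in segments that are parallel to the $y$-axis and cross $\Int\Delta_2$.
\item In the chart $\psi_1$ we have $\Delta_1=Z(a)\times\{0\}\times[-a,a]$. The bar arrives along the negative $y$-axis. Otherwise it meets the chart only in segments $\{z=0,\,y=y_p\}$ with $|y_p|<a$, one for each $p\in b\cap\Int\Delta_1$.
\end{itemize}
Such charts exist because a reparametrization of a ball can move finitely many interior points anywhere. The conditions are invariant under $x\mapsto-x$, so we may take the charts to preserve orientation.

By Darboux's theorem and the disc theorem, an ambient isotopy carries both charts to conformal ones. We let it carry the barbell along. Then $\omega_i=(\psi_i)_*\omega$ are local symplectic forms, and continuing $\omega_2$ along $b$ gives a constant multiple of $\omega_1$. Shrinking the chart $\psi_i$ by a factor $\epsilon<1$, again by an ambient isotopy, multiplies $\omega_i$ by $\epsilon^{-2}$. By shrinking one of the two charts we arrange that
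\begin{equation}\label{eq:normalise}
  \text{the continuation of $\omega_2$ along the whole bar is $\omega_1$.}
\end{equation}

The symplectic $2$-planes that contain a given line form an affine space. So along the part of $b$ after the origin of $\psi_2$ we can choose a field of symplectic planes that contains the tangent direction and is parallel to the $w$-plane in both charts. Thickening the bar in these planes gives an open, connected, embedded symplectic surface $\Sigma\subset M$. It is a neighborhood of the union of this part of $b$ and the two squares $\psi_i(0\times S)$.

We now undo the crossings of the bar with the first square. Let
\[
  \Lambda=S_2\cup\text{band}\cup S_1
\]
be the disc made of two copies $S_1,S_2$ of $S$ and a band from the top edge of $S_2$ to the bottom edge of $S_1$. Let $j\colon\Lambda\to\Sigma$ be an immersion that is given by $\psi_i$ on $S_i$ and embeds the band as a narrow strip around the bar. We take the strip so narrow that it crosses $j(S_1)$ within $\{|y|<a\}$, and crosses $\psi_2(Q)$ within $\psi_2(H_2)$, away from the lateral boundary of that tube. Continuing $\omega_2$ over $\Lambda$ gives an area form $\sigma$. By~\eqref{eq:normalise} it equals $dx\wedge dy$ on both squares.

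The next lemma is an instance of the Darboux--Weinstein theorem for lcs manifolds~\cite{OS}. We give the proof because we need the precise scaling. Put
\[
  \kappa_p=\exp\Big(-\tfrac12\int_{\gamma_p}\eta\Big).
\]

\begin{lem}\label{L:ribbon}
For all small $\rho>0$, the map $j$ extends to a conformal immersion
\[
  \iota\colon(Z(\rho)\times\Lambda,\ \omega'+\sigma)\longrightarrow M
\]
that is given by $\psi_i$ over a neighborhood of $S_i$. Its only double points are
\begin{equation}\label{eq:double}
  \iota(z,w)=\iota(\kappa_pz,w'),
\end{equation}
where $w$ lies in the stretch of the band that crosses the first square through $p$, and $w'\in S_1$ satisfies $j(w')=j(w)$.
\end{lem}
\begin{proof}
Lift $j$ to the universal cover $\wt\Sigma$. Choose the primitive $\vartheta$ of $\eta$ on $\wt\Sigma$ for which $e^{-\vartheta}\Omega$ extends $\sigma$, and denote this extension by $\sigma$ as well. A deck transformation $\gamma$ satisfies $\vartheta\circ\gamma=\vartheta+\eta(\gamma)$, where $\eta(\gamma)$ is its period. Let it act on $\R^{2n-2}\times\wt\Sigma$ by
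\[
  \gamma(z,w)=\big(e^{-\eta(\gamma)/2}z,\ \gamma w\big).
\]
This action preserves $\Omega_0=e^{\vartheta}(\omega'+\sigma)$. So the quotient is a vector bundle $E\to\Sigma$ whose total space carries the lcs form $\Omega_0$, with Lee form $d\vartheta$.

Both $E$ and the $\Omega$-orthogonal complement of $T\Sigma$ in $TM$ are symplectic vector bundles over $\Sigma$. The charts identify them near the two squares. The identification extends over $\Sigma$, because the symplectic group is connected and $\Sigma$ is obtained from the squares, up to homotopy, by attaching $1$-cells. We thus get a tubular neighborhood $\nu$ of $\Sigma$, defined near the zero section of $E$. It is given by the charts near the squares, and $\nu^*\Omega=\Omega_0$ at all points of the zero section.

Write $\nu^*\eta=d\vartheta+d\xi$, where $\xi$ vanishes on the zero section, and put $\Omega_1=e^{-\xi}\nu^*\Omega$. This form has Lee form $d\vartheta$. It equals $\Omega_0$ along the zero section and over a neighborhood of the squares. On the cover, the forms
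\[
  \wt\omega_t=e^{-\vartheta}\big((1-t)\Omega_0+t\Omega_1\big),\qquad t\in I,
\]
are symplectic near the zero section. The fibrewise radial homotopy formula gives a primitive of $\wt\omega_1-\wt\omega_0$ that vanishes along the zero section and over a neighborhood of the squares. Deck transformations are linear on the fibres, so they multiply this primitive and $\wt\omega_t$ by the same constant. Hence the Moser vector field descends to $E$. Its flow exists near the compact set $j(\Lambda)$, and corrects $\nu$ to a conformal embedding of a neighborhood of $j(\Lambda)$ in $E$.

Let $\iota$ be the composite of this embedding with the natural map $Z(\rho)\times\Lambda\to E$. Double points can only lie over double points $j(w)=j(w')$ of $j$, and these are as in the statement. A path in $\Lambda$ from $w$ to $w'$ maps to a loop homotopic to $\gamma_p$. So~\eqref{eq:double} follows from the definition of $E$.
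\end{proof}

\subsection{Completing the proof of Theorem~\ref{mainT:realise}}\label{subsec:proofB}
The hypothesis of Theorem~\ref{mainT:realise} says that $\kappa_p<1$ for every $p$. Choose $\rho<a$ so small that Lemma~\ref{L:ribbon} applies, and that $\iota(Z(\rho)\times(\Lambda\sm S_2))$ meets $\psi_2(Q)$ only inside $\psi_2(H_2)$, away from the lateral boundary. Then choose $\rho_1>0$ with
\begin{equation}\label{eq:radii}
  \kappa_p\rho<\rho_1<\rho\qquad\text{for all }p.
\end{equation}
This is the only place where the hypothesis is used.

Glue $Q$ and $Z(\rho)\times\Lambda$ along $Z(\rho)\times S_2\subset Q$. The result is a symplectic manifold $\sD$ diffeomorphic to a ball, and $\psi_2$ extends $\iota$ to a conformal immersion $\iota\colon\sD\to M$. The ball contains the tube $H_2\subset Q$, which misses $Z(\rho)\times\Lambda$ because $r,\rho<1/2$. It also contains the tube
\[
  H_1=Z(\rho_1)\times[-2,2]\times[-a,a]\ \subset\ Z(\rho)\times S_1.
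\]
By~\eqref{eq:double} and~\eqref{eq:radii}, the thickened band passes over the first square strictly inside $\iota(H_1)$. It passes through $\psi_2(Q)$ strictly inside $\iota(H_2)$. So $\iota$ embeds the closure $\sB$ of $\sD\sm(H_1\cup H_2)$. It is a thickening of the given barbell, once we shrink $\Delta_1$ in the $z$-directions from radius $a$ to radius $\rho_1$.

It remains to represent the model barbell class by symplectomorphisms supported in $\Int\sB$. Their pushforwards under $\iota$, extended by the identity, then lie in $\Aut_c(M)$.

Let $R_i\subset S_i$ be the two copies of $R$. They lie inside the two copies of the round disc of radius $3/2$, which are area-preserving embeddings of one closed disc in $\Int\Lambda$. By the disc theorem and Moser's argument, a compactly supported area-preserving isotopy $h_t$ of $\Int\Lambda$ carries the copy in $S_2$ to the copy in $S_1$. So $h=h_1$ maps $R_2$ to $R_1$ by the identity in coordinates. Since $\Lambda$ is a disc, $h_t$ is generated by a compactly supported Hamiltonian $L_t$.

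Choose a function $\chi$ that equals $1$ near $[0,\rho_1]$ and $0$ near $[\rho,\infty)$. Let $F$ be the time-one map of the Hamiltonian $\chi(|z|)L_t(w)$ on $Z(\rho)\times\Lambda$, extended by the identity to $\sD$. It is supported in $\Int\sD\sm H_2$, and
\begin{equation}\label{eq:F}
  F(z,w)=(z,h(w))\qquad\text{for $z$ in a neighborhood of $Z(\rho_1)$.}
\end{equation}
Extend the maps $g_{u,t}$ of Lemma~\ref{L:model} by the identity to $\sD$, and define
\[
  \phi_{u,t}=F\circ g_{u,t}\circ F^{-1}.
\]
These are symplectomorphisms supported in $\Int\sD\sm H_2$. They are the identity if $t=0$ or $u\in\partial I^{d-4}$. The following lemma finishes the proof of Theorem~\ref{mainT:realise}.

\begin{lem}\label{L:identify}
The maps $\phi_{u,1}$ are supported in $\Int\sB$, and the family $u\mapsto\phi_{u,1}$ represents the model barbell class up to sign.
\end{lem}
\begin{proof}
Let $(z,w)$ lie in a small neighborhood of $H_1$. By~\eqref{eq:F} we have $F^{-1}(z,w)=(z,h^{-1}w)$. If $w\in R_1$, this point lies in the set $A$ of Lemma~\ref{L:model}, where $g_{u,t}$ acts as $P_{c(u,t)}$. If $w\notin R_1$, then $h^{-1}w\notin R_2$, and every $g_{u,t}$ fixes the point. In both cases $g_{u,1}$ fixes it. So $\phi_{u,1}$ is the identity near $H_1$, which is the first claim.

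The embeddings $\phi_{u,t}|_{H_1}$ therefore equal the inclusion on the whole boundary of the parameter cube, and define a class $\tau\in\pi_{d-3}\Emb(H_1,\sG)$. The family $\phi_{u,t}$ is an ambient extension of them, so $u\mapsto\phi_{u,1}$ represents $\partial\tau$. We must show that $\tau$ is a twirl.

We may check this after applying $F^{-1}$. As we just saw, the part of the tube $F^{-1}(H_1)$ over $R_2$ is then moved by $P_{c(u,t)}$. The rest of the tube is stationary and lies outside $Z(4)\times R_2$. Replace $P_{c(u,t)}$ by $P_{sc(u,t)}$ for $s\in I$. By Lemma~\ref{L:model}(3) the moving part stays in $Z(4)\times R_2$, so the tube remains embedded. This contracts the family in $\Emb(H_1,\sD)$.

During the contraction the moving part of the core traces out the points
\[
  \big(sf(x)(v-v_0),\ x,\ 0\big),\qquad s\in I,\quad |x|\leq1,\quad v=v(u,t)\in S^{d-3}.
\]
Such a point lies on the core $\{z=-v_0,\,x=0\}$ of $H_2$ only when $x=0$, $s=1/2$ and $v=-v_0$. This intersection is transverse in the variables $(s,x,v)$, and $v(u,t)$ has degree one. Hence $\sw(\tau)=\pm1$.
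\end{proof}

\subsection{Consequences}\label{subsec:consequences}
For the torus we need a classical fact; compare Burghelea's splitting of $\Diff(N\times S^1)$ in~\cite{Bu}, and the unwrapping of $T^4$ in~\cite{T4}.

\begin{lem}\label{L:unwrap}
For a connected manifold $N$ without boundary, the extension map $\Diff_c(N\times(0,1))\to\Diff_c(N\times\R/\Z)$ is injective on all homotopy groups.
\end{lem}
\begin{proof}
Let $\varphi_u$ be a based family supported in $N\times[\epsilon,1-\epsilon]$. Suppose that $\varphi_{u,t}$ is a based homotopy in $\Diff_c(N\times\R/\Z)$ from the identity to $\varphi_u$. Lift it, starting at the identity, to diffeomorphisms $\wt\varphi_{u,t}$ of $N\times\R$. The lift $\wt\varphi_{u,1}$ is the product of all integer translates of $\varphi_u$, composed with a deck transformation. This deck transformation can be nontrivial only if $N$ is compact and we are considering $\pi_0$. In that case we remove it by composing the isotopy with full rotations of $\R/\Z$.

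Let $\theta$ be the product of $\id_N$ with a diffeomorphism of $\R$ that equals $s\mapsto s$ for $s\leq-\epsilon$ and $s\mapsto s+1$ for $s\geq\epsilon$. The lifts commute with integer translations, so the commutators $\wt\varphi_{u,t}\,\theta\,\wt\varphi_{u,t}^{-1}\,\theta^{-1}$ are supported in a common compact set. For $t=0$ they are the identity. For $t=1$ they equal $\varphi_u$, because conjugation by $\theta$ deletes exactly the factor over $[0,1]$ from the product of translates. So $\varphi_u$ is nullhomotopic in $\Diff_c(N\times\R)\simeq\Diff_c(N\times(0,1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainT:infinite}]
Choose an open set $U\cong S^1\times\Int D^{d-1}$ in $M$ as follows. For $S^1\times\R^{d-1}$ take all of $M$. For $T^d$ take $S^1\times(0,1)^{d-1}$, where $S^1$ is a coordinate circle with nonzero Lee period. For $S^1\times S^3$ take the product of $S^1$ with an open hemisphere. In each case orient $S^1$ so that its Lee period is positive.

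Each barbell $\delta_k$ of Theorem~\ref{T:BG} has two return loops, one for each ball. A regular neighborhood of $\Delta_1\cup b\cup\Delta_2$ collapses to a graph whose first homology these loops generate. If both have winding number zero around $S^1$, the graph is nullhomotopic in $U$, and by general position it lies in a ball. The class of $\delta_k$ then vanishes in $\pi_{d-4}\Homeo_\partial(S^1\times D^{d-1})$ by the Alexander trick.

By Theorem~\ref{T:BG}(1), either the $\delta_k$ that have a return loop of positive winding number, or those that have one of negative winding number, generate a subgroup of infinite rank. In the second case we replace all barbells by their images under a reflection of $S^1$, which preserves both conclusions of Theorem~\ref{T:BG}. After exchanging the two balls where necessary, we get an infinite set $J$ of indices with two properties. The classes of the $\delta_k$ for $k\in J$ are linearly independent in $\pi_{d-4}\Diff_c(U)$, and these barbells satisfy the hypothesis of Theorem~\ref{mainT:realise}.

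Choose disjoint open round balls $D_k\subset D^{d-1}$ for $k\in J$, and isotope $\delta_k$ into $S^1\times D_k$. Theorem~\ref{mainT:realise}, applied to the lcs manifold $S^1\times D_k$, lifts the class of $\delta_k$ to $\pi_{d-4}\Aut_c(M)$. The lifts commute, since they have disjoint supports. Their images in $\pi_{d-4}\Diff_c(M)$ are linearly independent. For $M=U$ we have just seen this, for $T^d$ it follows from $d-1$ applications of Lemma~\ref{L:unwrap}, and for $S^1\times S^3$ it follows from Theorem~\ref{T:BG}(2). So the lifts generate the required subgroup.

For $M=S^1\times\R^3$, the group $\pi_0\Aut_c(M)$ maps onto a subgroup of infinite rank of the abelian group in Theorem~\ref{T:BG}(1), so it is not finitely generated. The manifold $M=S^1\times S^3$ has finitely many homotopy classes of self-equivalences. The classes homotopic to the identity thus have finite index in $\pi_0\Aut_c(M)$, and they map onto a subgroup of infinite rank of $\Gamma$. So this group is not finitely generated either.
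\end{proof}

The case of the Hopf surface has a consequence in which lcs structures do not appear. Recall that the space of all symplectic embeddings of the closed unit ball $B^4$ in $\R^4$ is connected.

\begin{cor}\label{cor:balls}
Fix $0<\lambda<1$. The space of symplectic embeddings of $B^4$ in $\R^4$ whose image $B$ satisfies $\lambda B\subset\Int B$ has infinitely many components. Infinitely many of them remain distinct in the space of smooth embeddings with this property.
\end{cor}
\begin{proof}
Let $M$ be the quotient of $\R^4\sm0$ by multiplication by $\lambda$. The proof above gives $\varphi\in\Aut_c(M)$ that has infinite order in $\Gamma$ and is supported in the interior of an embedded copy of $\sB$. As $\sB$ is simply connected, its preimage in $\R^4\sm0$ is a locally finite disjoint union of compact copies. Let $\wt\varphi$ be the lift supported in these copies. It commutes with $\lambda$, and it is symplectic because its conformal factor is constant.

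Only finitely many of the copies meet $\partial B^4$. Let $\Phi\in\Symp_c(\R^4)$ agree with $\wt\varphi$ on these and with the identity elsewhere. For $m\in\Z$ the ball $B_m=\Phi^m(B^4)$ equals $\wt\varphi^m(B^4\sm0)\cup\{0\}$, so $\lambda B_m\subset\Int B_m$.

Any ball $B$ with $\lambda B\subset\Int B$ contains $0$ in its interior, and $\partial B$ projects to an embedded sphere in $M$. A path of such balls gives an isotopy of spheres. The boundary of $B_m$ projects to $\varphi^m(\mathrm{pt}\times S^3)$, and these spheres are pairwise nonisotopic by Theorem~\ref{T:BG}(2).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{Finite covers}\label{sec:covers}

\subsection{The work of Gromov and McDuff}
We use the following two results, in the form given in \cite[\S\S9.4--9.5]{MS}.

\begin{thm}[\cite{Gr,MS}]\label{T:Gromov}
\hfill
\begin{enumerate}
\item If $W\subset\R^4$ is open and convex, then $\Symp_c(W)$ is connected.
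\item Let $N$ be a connected symplectic $4$-manifold with $H_2(N)=0$, and let $V\subset\R^4$ be compact and convex. Let $e\colon\R^4\sm V\to N$ be a symplectomorphism onto the complement of a compact set, taking the end of $\R^4$ to the end of $N$. Then for each neighborhood of $V$ there is a symplectomorphism $\R^4\to N$ that equals $e$ outside this neighborhood.
\end{enumerate}
\end{thm}

\subsection{Completing the proof of Theorem~\ref{mainT:virtual}}
Write the standard contact form on $\R^3$ as $\alpha=dq+y\,dq'$. In the coordinates $p=e^s$ and $p'=e^sy$ we have $e^s\alpha=p\,dq+p'dq'$. So the universal cover of $X_\ell$ is the symplectic half-space $W=\{p>0\}\subset\R^4$. The generating deck transformation $T$ multiplies $p$, $p'$ and the symplectic form by $e^\ell$.

An automorphism $\varphi\in\Aut_c(X_\ell)$ is the identity outside the product of $S^1$ with a ball. It therefore has a lift $\wt\varphi$ to $W$ that is the identity on the preimage of this outer region. The lift is symplectic, commutes with $T$, and changes $\log p$ by a bounded amount. Its support meets each slab $\{p_0\leq p\leq p_1\}\subset W$ in a compact set. Let $\Pi=\{p=1\}$.

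\begin{lem}\label{L:cut}
There is $\psi\in\Symp_c(W)$ that agrees with $\wt\varphi$ near $\Pi$.
\end{lem}
\begin{proof}
The hypersurface $\wt\varphi(\Pi)$ equals $\Pi$ outside a compact set. It divides $\R^4$ into two closed regions, and we let $N_-$ be the one that contains $\{p\leq0\}$. Form a symplectic manifold $N$ by gluing $\{p\geq1\}$ to $N_-$ using $\wt\varphi$. The Mayer--Vietoris sequence for $\R^4$ gives $H_2(N)=H_2(N_-)=0$.

Write $\zeta=(q,p',q')$. Choose $0<p_0<1/2$ with $\wt\varphi(\{p\geq1/2\})\subset\{p>p_0\}$. Then choose $C_0$ so that $\wt\varphi$ is the identity on $\{p_0\leq p\leq1,\ |\zeta|\geq C_0\}$. Put
\[
  V=\{p_0\leq p\leq1/2,\ |\zeta|\leq C_0\}.
\]
Define $e\colon\R^4\sm V\to N$ to be the tautological map on $\{p\geq1\}$, the map $\wt\varphi$ on $\{1/2<p\leq1\}$, and the inclusion into $N_-$ elsewhere. By the choice of $p_0$ and $C_0$ these pieces fit together to a symplectic embedding as in Theorem~\ref{T:Gromov}(2).

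Apply that theorem with a neighborhood of $V$ that is relatively compact in $\{0<p<1\}$. The resulting symplectomorphism restricts to a symplectomorphism $\{p\leq1\}\to N_-$. It equals $\wt\varphi$ near $\Pi$, and is the identity outside a compact subset of $W$. The same argument applies on the other side of $\Pi$, with $V$ contained in a slab $\{2\leq p\leq p_1\}$. The two maps together define $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainT:virtual}]
By Theorem~\ref{T:Gromov}(1) there is a path $\psi_t$ in $\Symp_c(W)$ from the identity to $\psi$. It is supported in $\{|\log p|<C_1\}$ for some $C_1$. Let $m$ be any integer with $m\ell>2C_1$. The maps $T^{im}\psi_tT^{-im}$ for $i\in\Z$ are symplectic and have disjoint supports. Their product $\Psi_t$ descends to a path in $\Aut_c(X_{m\ell})$.

The path $\Psi_t^{-1}\wt\varphi$ starts at $\wt\varphi$. It ends at a map that is the identity near $\Pi$, and hence near all the hyperplanes $T^{im}\Pi$. This map is the periodic extension of a compactly supported symplectomorphism of the open slab $\{1<p<e^{m\ell}\}$. The slab is convex, so Theorem~\ref{T:Gromov}(1) gives a compactly supported symplectic isotopy from that symplectomorphism to the identity. Extending it periodically and passing to $X_{m\ell}$ completes the proof.
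\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\end{document}
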